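\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\Prob{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\eps{\varepsilon}

\title{Real analytic K-diffeomorphisms without roots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We construct a real analytic volume preserving diffeomorphism which has the K property and has no measurable root of any order. The construction rests on a rigidity theorem for skew products over a toral automorphism. If the fiber is the product of a horocycle flow and an iterated circle extension, then the skew product determines the action of $\R\times\Z$ on the latter. Other applications include real analytic K-diffeomorphisms which are weakly isomorphic, or have the same square, without being isomorphic.
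\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
By Ornstein's theory, a Bernoulli shift has roots of all orders and embeds in a flow, and two Bernoulli shifts which are factors of each other are isomorphic (see \cite{Orn74}). All these statements fail for K-automorphisms. There are K-automorphisms with no square root \cite{Orn73}, with no roots at all \cite{Cl72, Hof99}, and with two non isomorphic square roots \cite{Rud76}. There are also K-automorphisms which are weakly isomorphic but not isomorphic \cite{Hof99}. These examples come from combinatorial constructions on abstract measure spaces, which leaves open whether a volume preserving K-diffeomorphism can behave in the same way.

Skew products over hyperbolic maps provide smooth K-systems which are not Bernoulli \cite{Kat80, Rud88, KRHV}, and large families of such systems which are pairwise non isomorphic \cite{Aus, GK}. These results tell two given maps apart. To exclude roots, one has to control all measurable maps commuting with a given one. To our knowledge, none of the four phenomena above has been exhibited for K-diffeomorphisms. (For weak isomorphism of zero entropy diffeomorphisms see \cite{KLR}.) We show that all of them occur in the real analytic category.

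Our examples have the following form. Throughout the paper $X=\T^2$ carries Lebesgue measure, and
$$ f(x_1,x_2)=(2x_1+x_2,\;x_1+x_2),\qquad \tau(x)=1+\tfrac12\cos 2\pi x_1 .$$
A {\em fiber} is a Lebesgue probability space $Z$ with a measure preserving flow $\Phi_t$ and an automorphism $R$ commuting with it. We consider
$$ F_Z(x,z)=\big(fx,\;R\,\Phi_{\tau(x)}z\big)$$
with the product measure. For $R=\mathrm{id}$ this is Katok's construction \cite{Kat80}. We look for fibers such that a root of $F_Z$ yields a root of $R$. The difficulty is that an isomorphism need not respect the projection to $X$. The argument has two steps.

(1) If the fiber has a horocycle flow as a direct factor, then, for the fibers considered below, every isomorphism preserves $\tau$ up to a coboundary. Here we use the renormalization of time changes introduced by Ratner \cite{Rat86} and developed by Lindenstrauss and Wei \cite{LW}. To apply it, we lift the suspension of $f$ to a Poisson action of $\mathrm{SL}_2(\R)$. The discrete time map $R$ cannot be renormalized, and it must have infinite order if all roots are to be excluded. We deal with it by removing the coordinates on which it acts, one circle at a time.

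(2) Once $\tau$ is preserved, a Hopf argument recovers those coordinates.

The results are stated in Section \ref{ScRes}, and Section \ref{ScBack} collects the facts used in the proofs. Sections \ref{ScMatch} and \ref{ScTime} treat time changes. The rigidity theorem is proved in Section \ref{ScRig}, and the examples are given in Section \ref{ScEx}. The Hopf argument, which also gives the K property, is in the appendix.

\section{Results}\label{ScRes}
Isomorphisms, factors and roots are understood in the measurable sense. We write $C(F)$ for the group of all measure preserving automorphisms commuting with $F$.

\begin{theorem}\label{ThRoots}
There are a real analytic volume preserving K-diffeomorphism $F$ of a closed manifold of dimension $9$ and a homomorphism $\deg: C(F)\to\Z$ with $\deg F=1$. In particular, $F$ has no root of any order $k\geq2$, and $F$ does not embed in a measurable flow.
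\end{theorem}

\begin{theorem}\label{ThPairs}
There are pairs $F_1,F_2$ of non isomorphic real analytic volume preserving K-diffeomorphisms of closed manifolds such that

(a) $F_1^2=F_2^2$ (in dimension $6$);

(b) each of $F_1,F_2$ is a factor of the other through a finite analytic covering (in dimension $9$).
\end{theorem}

Let $G=\mathrm{SL}_2(\R)$, and put
$$h_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
k_c=\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad
\Delta_T=\begin{pmatrix}T^{1/2}&0\\0&T^{-1/2}\end{pmatrix}.$$
A {\em $G$-space} is a probability preserving action of $G$. We regard it as a fiber with $\Phi_t=h_t$ and $R=\mathrm{id}$. The letter $Y$ always denotes a $G$-space $G/\Gamma$, where $\Gamma$ is a cocompact lattice. Products of fibers carry the diagonal action.

\begin{definition}
A fiber $V$ is a {\em tower of height $n$} if there are principal circle bundles
$$V=V_n\to V_{n-1}\to\dots\to V_0=\{\mathrm{point}\}$$
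with the following properties. Each $V_j$ carries a smooth volume preserving action of $\R\times\Z$. The circle action on $V_j$ preserves volume and commutes with this action, and the quotient is $V_{j-1}$. The tower is {\em ergodic} if the flow $\Phi_t$ on $V$ is ergodic.
\end{definition}

\begin{theorem}\label{ThRig}
Let $V$ and $V'$ be ergodic towers.

(a) $F=F_{Y\times V}$ has the K property.

(b) Let $S=(S_X,S_Y,S_V)$ be an isomorphism from $F$ to $F_{Y\times V'}$. Then there are a real measurable function $u$ and an isomorphism $\xi:V\to V'$ of $\R\times\Z$ actions such that
\begin{equation}\label{EqRig}
\tau\circ S_X=\tau+u\circ F-u,\qquad S_V(x,y,v)=\Phi_{u(x,y,v)}\,\xi(v).
\end{equation}
Thus $F_{Y\times V}$ and $F_{Y\times V'}$ are isomorphic if and only if $V$ and $V'$ are.
\end{theorem}

\section{Background}\label{ScBack}
We realize $G$-spaces as continuous actions on compact metric spaces. An equivariant map between flows is always modified on a null set so that it is equivariant at every point of an invariant set of full measure. Both are possible by \cite{Zim84}.

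The following lemma extends the K property proved in \cite{Kat80}. Its proof is in the appendix.

\begin{lemma}\label{LmK}
Let $Z$ be any fiber. If a bounded function is measurable with respect to the Pinsker algebra of $F_Z$, then it does not depend on $x$ and it is invariant under $\Phi_t$. This applies in particular to $F_Z$-invariant functions. If $\Phi_t$ is ergodic, then $F_Z$ has the K property.
\end{lemma}

The horocycle flow on $Y$ is mixing, so Theorem \ref{ThRig}(a) follows.

\begin{definition}
A $G$-space has a {\em spectral gap} if the averaging operator of some probability measure on $G$ has norm less than $1$ on the space $L^2_0$ of zero mean functions.
\end{definition}

Such a space is ergodic, so $h_t$ is mixing on it by the Howe--Moore theorem. It is well known that $Y$ has a spectral gap. Since $G$ is not amenable, some averaging operator has norm less than $1$ in the regular representation. Taking the mean of two measures, we see that a spectral gap persists if a subrepresentation of a multiple of the regular representation is added to $L_0^2$.

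Let $W$ be the special flow over $f$ with roof $\tau$. If $Z$ is a $G$-space, then the map $(x,z,s)\mapsto((x,s),h_sz)$ identifies the special flow over $F_Z$ with roof $\tau$ with the product flow on $W\times Z$.

\begin{lemma}\label{LmPoisson}
$W$ is a Bernoulli flow. If $Z$ has a spectral gap, then $W\times Z$ is a factor of the flow $h_t$ on a $G$-space with a spectral gap.
\end{lemma}

\begin{proof}
An eigenvalue $\lambda\ne0$ of $W$ would give a nonzero bounded solution of $\varphi\circ f=e^{2\pi i\lambda\tau}\varphi$. This contradicts Lemma \ref{LmK} for the circle flow of speed $\lambda$. So $W$ is a weakly mixing volume preserving Anosov flow, and such flows are Bernoulli \cite{Rat74}.

Let $P$ be the Poisson process on $G$ with Haar intensity, on which $G$ acts by left translations. The flow $h_t$ on $P$ is Bernoulli of infinite entropy, and so is the product flow on $W\times P$. Any two such flows are isomorphic \cite{Orn74, OW87}. Hence $W$ is a factor of $(P,h_t)$, and $W\times Z$ is a factor of $(P\times Z,h_t)$. Finally, $L^2_0(P)$ is the sum of the positive symmetric powers of $L^2(G)$. So $L_0^2(P)\otimes L^2(Z)$ embeds in a multiple of the regular representation, and $P\times Z$ has a spectral gap.
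\end{proof}

\begin{definition}
Let $F$ be an automorphism, $\beta$ a real measurable function and $\beta_n=\sum_{j=0}^{n-1}\beta\circ F^j$. We call $\beta$ {\em tame} if there is a finite measurable function $D\geq0$ such that almost everywhere
$$|\beta_n-n|\leq (D+D\circ F^n)\,n^{2/3}\quad\text{for all } n\geq1 .$$
\end{definition}

Adding a measurable coboundary preserves tameness. The functions $\tau\circ f^j-1$ are orthogonal, so $\int(\tau_n-n)^2=n/8$. Stationary sums with second moment $O(n)$ are almost surely $o(n^{1/2+\eps})$ for each $\eps>0$ (see e.g.\ \cite[Lemma 8.1]{DDKN}). Hence $\tau$ is tame.

We write $\|\cdot\|$ for the largest absolute value of the entries of a matrix, and $d$ for a Riemannian distance on $Y$. We will often use that
\begin{equation}\label{EqConj}
\Delta_T^{-1}\begin{pmatrix}a&b\\c&d\end{pmatrix}\Delta_T=\begin{pmatrix}a&b/T\\cT&d\end{pmatrix}.
\end{equation}
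Since $Y$ is compact, there is $\rho>0$ such that
\begin{equation}\label{EqInj}
gy=y \text{ for some } y\in Y \text{ and } \|g-I\|\leq\rho\quad\Longrightarrow\quad g=I.
\end{equation}
By \eqref{EqConj} and \eqref{EqInj}, the flow $h_t$ acts freely on $Y$.

\section{Matchings of horocycles}\label{ScMatch}
\begin{definition}
An {\em $(M,\eps)$-matching} of $y,y'\in Y$ is a $1$-separated set $A\subset\R$ together with a function $q:A\to\R$ such that for all $s,t\in A$
\begin{equation}\label{EqHol}
|q(t)-q(s)-(t-s)|\leq M|t-s|^{2/3}
\end{equation}
and
$$h_{q(t)}y'=g_th_ty,\quad\text{where}\quad g_t=\begin{pmatrix}a_t&b_t\\c_t&d_t\end{pmatrix},\quad \|g_t-I\|\leq\eps.$$
\end{definition}

The next statement is a version of the basic lemma of \cite{Rat86}. We prove it in the form that we need.

\begin{lemma}\label{LmMatch}
For each $M\geq1$ there are $\eps=\eps(M)>0$, $C$ and $T_0$ such that every $(M,\eps)$-matching has the following properties.

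(a) If an interval of length $T\geq T_0$ contains at least $T/M$ points of $A$, then one of them satisfies $|c_t|\leq T^{-5/4}$ and $|d_t-1|\leq CT^{-1/4}$.

(b) If $\#(A\cap[0,T])\geq T/M$ for all large $T$, then $y'\in h_\R y$.
\end{lemma}

\begin{proof}
The constants $C$ below depend only on $M$ and $Y$. Write $s\sim t$ if $h_{-q(s)}g_sh_s=h_{-q(t)}g_th_t$. We will show that the equivalence classes with large $|c_t|$ are small and far apart.

We claim that there is $\eta\in(0,1/10)$ such that, if $\eps\leq\eta^2$ and $Q\geq\eta^{-2}$, then
\begin{equation}\label{EqSep}
|c_s|,|c_t|\leq 1/Q\ \text{ and }\ |t-s|\leq\eta^2Q\quad\Longrightarrow\quad s\sim t.
\end{equation}
Indeed, the matrix $g_t^{-1}h_{q(t)-q(s)}g_sh_{s-t}$ fixes $h_ty$, and $|q(t)-q(s)|\leq(M+1)|t-s|$. After the conjugation \eqref{EqConj} with $T=\eta Q$, each of its four factors is within $(M+1)\eta$ of $I$. For small $\eta$ the product equals $I$ by \eqref{EqInj}. This proves \eqref{EqSep}.

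Next fix $s\in A$, and let $a,b,c,d$ be the entries of $g_s$. If $t\sim s$, then $g_t=h_{q(t)-q(s)}g_sh_{s-t}$. Multiplying out, we get
\begin{equation}\label{EqClass}
c_t=c,\qquad d_t=d-c(t-s),\qquad q(t)-q(s)=m(t)+b_t/d_t,
\end{equation}
where
$$m(t)=\frac{a(t-s)-b}{d-c(t-s)},\qquad m'(t)=\frac1{(d-c(t-s))^2}.$$
On the convex hull of the class we have $|d-c(t-s)-1|\leq\eps$, and so $|m''|\geq|c|$. Suppose that the class contains $N\geq3$ points. Choose three of them, $t_1<t_2<t_3$, with both gaps at least $N/4$. By \eqref{EqHol} and \eqref{EqClass},
\begin{equation}\label{EqSlope}
\left|\frac{m(t_{i+1})-m(t_i)}{t_{i+1}-t_i}-1\right|\leq CN^{-1/3},\qquad i=1,2.
\end{equation}
These two slopes differ by at least $|c|(t_3-t_1)/2\geq|c|N/4$. Therefore
\begin{equation}\label{EqSize}
N\leq C|c|^{-3/4}.
\end{equation}
This bound also holds for $N\leq2$, because $|c|\leq1$.

To prove (a), discard the points of $A$ outside the given interval. Let $Q=2^j/\eps$ with $j\geq0$. By \eqref{EqSep}, at most $1+T/(\eta^2Q)$ classes satisfy $1/(2Q)<|c|\leq1/Q$. By \eqref{EqSize}, the number of points with $|c_t|>T^{-5/4}$ is at most
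$$\sum_{Q<T^{5/4}}C\Big(1+\frac TQ\Big)Q^{3/4}\leq C\big(T^{15/16}+\eps^{1/4}T\big).$$
This is less than $T/(2M)$ if $\eps$ is small and $T$ is large. By \eqref{EqSep}, the remaining points form a single class, which has at least $T/(2M)$ elements. By \eqref{EqSlope}, we have $|m'-1|\leq CT^{-1/3}$ somewhere on its convex hull. The function $d-c(t-s)$ varies by at most $T^{-1/4}$ there, and (a) follows.

To prove (b), let $t_j$ be the point given by (a) for $[0,2^j]$. By \eqref{EqSep} with $Q=2^{5j/4}$, we have $t_j\sim t_{j+1}$ for large $j$. By \eqref{EqClass}, this class has $c=0$. Hence $d_t$ is constant on it, and the constant must be $1$. Thus $g_{t_j}\in h_\R$.
\end{proof}

\section{Time changes for actions with a spectral gap}\label{ScTime}
\subsection{Statement}
In \cite{Rat86, LW} both flows are homogeneous. We need to allow an arbitrary $G$-space with a spectral gap as the source.

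\begin{theorem}\label{ThTime}
Let $(\Omega,\Prob)$ be a $G$-space with a spectral gap, and let $\psi:\Omega\to Y$ and $D:\Omega\to[0,\infty)$ be measurable. Suppose that on an $h_t$-invariant set of full measure, for all $t$,
$$\psi(h_t\omega)=h_{\alpha(\omega,t)}\psi(\omega),\qquad
|\alpha(\omega,t)-t|\leq\big(D(\omega)+D(h_t\omega)\big)(1+|t|)^{2/3}.$$
Then there is a measurable $u$ such that for each $t$, almost surely,
$$\alpha(\omega,t)-t=u(h_t\omega)-u(\omega).$$
\end{theorem}

Note that $\alpha$ is a cocycle, since $h_t$ acts freely on $Y$. Following \cite{Rat86}, set $\psi_T(\omega)=\Delta_T^{-1}\psi(\Delta_T\omega)$. Then $\psi_T(h_t\omega)=h_{\alpha_T(\omega,t)}\psi_T(\omega)$, where
\begin{equation}\label{EqAlphaT}
|\alpha_T(\omega,t)-t|\leq\big(D(\Delta_T\omega)+D(\Delta_Th_t\omega)\big)\frac{(1+T|t|)^{2/3}}{T}.
\end{equation}

\subsection{Asymptotic equivariance}
\begin{lemma}\label{LmEquiv}
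For each $g\in G$, we have $d(\psi_T(g\omega),g\psi_T(\omega))\to0$ in probability as $T\to\infty$.
\end{lemma}

\begin{proof}
The elements $g$ with this property form a group, which contains $h_t$ by \eqref{EqAlphaT}. So it suffices to treat $g=k_r$ with $|r|\leq1/10$ sufficiently small.

Choose a compact set $E$ with $\Prob(E)>0.99$ on which $\psi$ is continuous and $D$ is bounded. The implied constants below depend only on $E$. If $h_s\omega,h_t\omega\in E$ and $|t-s|\geq1$, then
\begin{equation}\label{EqIncr}
\alpha(\omega,t)-\alpha(\omega,s)=t-s+O(|t-s|^{2/3}).
\end{equation}
By the ergodic theorem and \eqref{EqIncr}, almost every $\omega$ has the following properties for all large $T$:

(i) the set of $t\in[0,2T]$ with $h_t\omega\notin E$ has measure at most $T/10$;

(ii) $\alpha(\omega,t)=t+O(T^{2/3})$ for all other $t\in[0,2T]$.

Put $c=r/T$, $\omega_1=\Delta_T\omega$ and $\omega_2=\Delta_Tk_r\omega=k_c\omega_1$. Both points have law $\Prob$. So both satisfy (i) and (ii) with probability tending to $1$, and we restrict to this event. Let $y_i=\psi(\omega_i)$ and $\alpha_i=\alpha(\omega_i,\cdot)$. We use the identity
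\begin{equation}\label{EqMob}
h_{m(t)}k_c=\ell_th_t,\qquad m(t)=\frac t{1-ct},\qquad
\ell_t=\begin{pmatrix}(1-ct)^{-1}&0\\c&1-ct\end{pmatrix}.
\end{equation}
For $|t|\leq2T$ we have $1/2\leq m'(t)\leq2$ and $\|\ell_t-I\|\leq3|r|$.

By (i), the set of $t\in[0,T]$ with $h_t\omega_1\in E$ and $h_{m(t)}\omega_2\in E$ has measure at least $T/2$. Choose an $L$-separated subset $B$ of it with $\#B\geq T/(4L)$. Here $L\geq4$ is fixed so large that the error in \eqref{EqIncr} is at most $|t-s|/2$ for $|t-s|\geq L$. For $t\in B$ set
$$p(t)=m(\alpha_1(t)),\qquad q(t)=\alpha_2(m(t)).$$
The points $p(t)$ are $1$-separated and lie in $[-4T,4T]$. By \eqref{EqIncr}, for $s,t\in B$,
$$q(t)-q(s)=m(t)-m(s)+O(|t-s|^{2/3}).$$
By \eqref{EqIncr} and (ii),
$$p(t)-p(s)=\frac{\alpha_1(t)-\alpha_1(s)}{(1-c\alpha_1(t))(1-c\alpha_1(s))}
=m(t)-m(s)+O\big(|t-s|^{2/3}+|t-s|T^{-1/3}\big).$$
The last error is $O(|t-s|^{2/3})$, since $|t-s|\leq T$. Hence the map $p(t)\mapsto q(t)$ satisfies \eqref{EqHol} with a constant $M\geq32L$ which does not depend on $r$ or $T$.

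For $t\in B$, both $h_t\omega_1$ and $h_{m(t)}\omega_2=\ell_th_t\omega_1$ lie in $E$. So their images $h_{\alpha_1(t)}y_1$ and $h_{q(t)}y_2$ under $\psi$ are uniformly close when $r$ is small. Also $h_{p(t)}k_cy_1=\ell_{\alpha_1(t)}h_{\alpha_1(t)}y_1$ by \eqref{EqMob}. Thus for small $r$ we have an $(M,\eps(M))$-matching of $k_cy_1$ and $y_2$.

Lemma \ref{LmMatch}(a) and \eqref{EqConj} give $t\in B$ and $g'\in G$ with
$$h_{q(t)}y_2=g'h_{p(t)}k_cy_1,\qquad \|\Delta_T^{-1}g'\Delta_T-I\|\leq CT^{-1/4}.$$
Applying $\Delta_T^{-1}$, we obtain
$$\psi_T(k_r\omega)=h_{-q(t)/T}\,(\Delta_T^{-1}g'\Delta_T)\,h_{p(t)/T}\;k_r\psi_T(\omega).$$
Here $p(t)/T$ is bounded, and $p(t)-q(t)=O(T^{2/3})$ by (ii). The lemma follows.
\end{proof}

\subsection{Convergence}
The spectral gap is used only in the next lemma. It serves the same purpose in \cite{LW}, where it enters through a pointwise ergodic theorem.

\begin{lemma}\label{LmConv}
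The maps $\psi^n=\psi_{2^n}$ converge in probability.
\end{lemma}

\begin{proof}
Let $n_j,m_j\to\infty$, and suppose that the laws of $(\psi^{n_j},\psi^{m_j})$ converge to a measure $\lambda$ on $Y\times Y$. By Lemma \ref{LmEquiv}, $\lambda$ is invariant under the diagonal action of $G$. We claim that $\lambda(d=0)$ is $0$ or $1$.

Let $\varphi_j=d(\psi^{n_j},\psi^{m_j})$. Choose $\eps_j\to0$ so slowly that the sets $B_j=\{\varphi_j\leq\eps_j\}$ satisfy $\Prob(B_j)\to\lambda(d=0)$. Fix $g\in G$ and $\eps>0$. By Lemma \ref{LmEquiv}, the probability that $\omega\in B_j$ and $\varphi_j(g\omega)>\eps$ tends to $0$. Hence
$$\limsup_j\Prob(B_j\setminus g^{-1}B_j)\leq\limsup_j\Prob(\eps_j<\varphi_j\leq\eps)\leq\lambda(0<d\leq\eps).$$
Letting $\eps\to0$, we get $\Prob(B_j\triangle g^{-1}B_j)\to0$ for every $g$. By dominated convergence and the spectral gap, $\Prob(B_j)(1-\Prob(B_j))\to0$. This proves the claim.

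Put $e_{n,m}=\int d(\psi^n,\psi^m)\,d\Prob$. Since $\psi^{n+1}=\Delta_2^{-1}\circ\psi^n\circ\Delta_2$, Lemma \ref{LmEquiv} gives $e_{n,n+1}\to0$. Suppose that $(\psi^n)$ is not Cauchy. Then for every small $\delta>0$ there are $n_j,m_j\to\infty$ with $e_{n_j,m_j}\to\delta$. So there is a limit law $\lambda_\delta$ under which $d$ has mean $\delta$. By the claim, $\lambda_\delta$ gives no mass to the diagonal.

A pair of nearby distinct points can be written as $(y,\exp(w)y)$ with a unique small $w\in\mathfrak{sl}_2(\R)\setminus\{0\}$. Sufficiently close to the diagonal, a fixed $g\in G$ acts on $w$ by $\mathrm{Ad}\,g$. As $\delta\to0$, the measures $\lambda_\delta$ concentrate near the diagonal. So any limit of the laws of the line $\R w$ is a $G$-invariant probability measure on the projective space of $\mathfrak{sl}_2(\R)$. No such measure exists. Indeed, as $t\to\infty$, $\mathrm{Ad}\,h_t$ moves every line towards the generator of $h_t$, while $\mathrm{Ad}\,k_t$ moves every line towards the generator of $k_t$.
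\end{proof}

\subsection{Proof of Theorem \ref{ThTime}}
Let $\zeta=\lim\psi^n$. By Lemma \ref{LmEquiv}, for each $g$ we have $\zeta(g\omega)=g\zeta(\omega)$ almost surely. Consider the set of $\omega$ such that
$$D(\Delta_T\omega)\leq T^{1/3}/4\quad\text{and}\quad \psi_T(\omega)=g\zeta(\omega)\text{ for some $g$ with }\|g-I\|\leq\eps(2).$$
Fix $T=2^n$ so large that this set has measure greater than $1/2$. For almost every $\omega$, the set $A$ of integers $t\geq0$ for which $h_t\omega$ belongs to it has density greater than $1/2$. By \eqref{EqAlphaT}, the function $q(t)=\alpha_T(\omega,t)$ on $A$ is a $(2,\eps(2))$-matching of $\zeta(\omega)$ and $\psi_T(\omega)$.

Lemma \ref{LmMatch}(b) gives $\psi_T(\omega)\in h_\R\zeta(\omega)$. Applying $\Delta_T$, we find that $\psi=h_u\zeta$ almost surely, for a unique and hence measurable function $u$. Therefore
$$h_{u(h_t\omega)+t}\,\zeta(\omega)=\psi(h_t\omega)=h_{\alpha(\omega,t)+u(\omega)}\,\zeta(\omega).$$
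The theorem follows because $h_t$ acts freely. \qed

\section{Rigidity of skew products}\label{ScRig}
\subsection{The cocycle}
\begin{proposition}\label{PrCocycle}
Let $Z$ be a $G$-space with a spectral gap, $V$ an ergodic tower, and $F=F_{Z\times V}$. Let $\psi:X\times Z\times V\to Y$ be a measurable map such that $\psi\circ F=h_\beta\psi$ with $\beta$ tame. Then $\beta-\tau$ is a measurable coboundary for $F$.
\end{proposition}

\begin{proof}
By Lemma \ref{LmK}, $F$ is ergodic. We use induction on the height of $V$.

Suppose first that $V$ is a point. Extend $\psi$ to the special flow over $F$ with roof $\tau$ by setting $\psi(\omega,s)=h_s\psi(\omega)$ for $0\leq s<\tau(\omega)$. When a point $w$ of the special flow moves for time $t$, its image moves along its horocycle for a time $\alpha(w,t)$. For $t>0$, the difference $\alpha(w,t)-t$ is the sum of $\beta-\tau$ over the crossings of the roof. There are at most $2|t|+1$ crossings, and both $\beta$ and $\tau$ are tame. So Theorem \ref{ThTime} applies to the lift of $\psi$ to the $G$-space of Lemma \ref{LmPoisson}. Let $u$ be the resulting function.

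When $w$ moves for time $t$, the conditional law of $u$ given $w$ is translated by $\alpha(w,t)-t$. Hence its smallest median $\bar u(w)$ solves the same cohomological equation on the special flow. Between the crossings $\alpha(w,t)-t$ is constant, so by Fubini's theorem $\bar u(\omega,s)$ is almost everywhere independent of $s$. At a crossing the equation reads $\beta-\tau=\bar u\circ F-\bar u$, as required.

Now let $V=V_n$ with $n\geq1$. The circle action on $V_n$ gives an action $\omega\mapsto\theta\omega$ commuting with $F$. We claim that for each $\theta$
\begin{equation}\label{EqSame}
\psi(\theta\omega)\in h_\R\psi(\omega)\quad\text{almost surely.}
\end{equation}
The set of such $\theta$ is a subgroup, so it is enough to consider small $\theta$.

Let $D$ be the function in the definition of tameness. Choose $M_1\geq1$ with $\Prob(D\leq M_1)>0.9$, and put $L=(4M_1)^3$ and $M=5L$. For small $\theta$, with probability greater than $0.9$ we have $\psi(\theta\omega)=g\psi(\omega)$ for some $g$ with $\|g-I\|\leq\eps(M)$. Let $E$ be the set where this holds and $D(\omega),D(\theta\omega)\leq M_1$. Then $\Prob(E)>0.7$. So for almost every $\omega$ there is an $L$-separated set $B$ of positive integers, of lower density at least $1/(4L)$, such that $F^j\omega\in E$ for $j\in B$. For $i<j$ in $B$,
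$$|\beta_j(\omega)-\beta_i(\omega)-(j-i)|\leq2M_1(j-i)^{2/3}\leq(j-i)/2,$$
and the same holds with $\theta\omega$ in place of $\omega$. Thus $\beta_j(\omega)\mapsto\beta_j(\theta\omega)$, $j\in B$, is an $(M,\eps(M))$-matching of $\psi(\omega)$ and $\psi(\theta\omega)$. Since $\beta_j(\omega)/j\to1$ along $B$, Lemma \ref{LmMatch}(b) gives \eqref{EqSame}.

By \eqref{EqSame} and Fubini's theorem, $\psi$ maps the Haar measure of almost every circle to a measure carried by one horocycle. This horocycle is an oriented line, and we let $\bar\psi$ be the smallest median of the image measure. Then $\bar\psi$ is constant on circles, and $\bar\psi=h_w\psi$ for a measurable function $w$. Hence
$$\bar\psi\circ F=h_{\bar\beta}\bar\psi,\qquad \bar\beta=\beta+w\circ F-w .$$
Since $h_t$ acts freely, $\bar\beta$ is also constant on circles. So $\bar\psi$ and $\bar\beta$ are defined on $X\times Z\times V_{n-1}$.

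It remains to check that $\bar\beta$ is tame on this quotient. It is tame on $X\times Z\times V_n$, with some function $D'$. For each circle, let $\bar D$ be the smallest number such that $D'\leq\bar D$ on at least two thirds of it. The map $F^j$ preserves the Haar measures of the circles. So on almost every circle the inequalities $D'\leq\bar D$ and $D'\circ F^j\leq\bar D\circ F^j$ hold together on a set of positive measure. Thus $\bar\beta$ is tame with the function $\bar D$. By induction $\bar\beta-\tau$ is a coboundary, and hence so is $\beta-\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{ThRig}(b)}
We have $S_Y\circ F=h_\beta S_Y$ with $\beta=\tau\circ S_X$. This function is tame, because $S_X$ is a factor map onto $f$. Proposition \ref{PrCocycle} gives $u$ satisfying the first equation in \eqref{EqRig}. Set $\chi=\Phi_{-u}S_V$. Then
\begin{equation}\label{EqChi}
\chi\circ F=R\,\Phi_{\tau(x)}\,\chi .
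\end{equation}
Let $\chi_j$ be the projection of $\chi$ to $V_j'$. We show by induction that $\chi_j=\xi_j(v)$, where $\xi_j:V\to V'_j$ is equivariant for $\R\times\Z$. This is trivial for $j=0$. Given $\xi_{j-1}$, let
$$\hat V=\{(v,v')\in V\times V_j':\ v'\text{ lies over }\xi_{j-1}(v)\}.$$
This is a fiber, with the diagonal action and with Haar measure on the circle over each $v$. Let $\varphi(x,y,v,v')$ be the element of the circle which moves $v'$ to $\chi_j(x,y,v)$. By \eqref{EqChi}, $\varphi$ is invariant under $F_{Y\times\hat V}$. By Lemma \ref{LmK}, it is a function on $Y\times\hat V$ which is invariant under the flow. Since the flow on $Y$ is weakly mixing, $\varphi$ does not depend on $y$. So $\chi_j$ depends only on $v$ and commutes with $\Phi_t$. By \eqref{EqChi} it also commutes with $R$. This completes the induction and gives an equivariant map $\xi$ satisfying \eqref{EqRig}.

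The image of the volume of $V$ under $\xi$ is an ergodic measure for $\Phi_t$. By \eqref{EqRig}, it agrees with the law of $S_V$, which is the volume of $V'$, on all flow invariant Borel sets. Hence the two measures coincide.

Finally, let $u'$ and $\xi'$ correspond to $S^{-1}$. Adding the two cohomological equations, we see that $u+u'\circ S$ is $F$-invariant, and so equals a constant $t_0$. Then $\xi'\circ\xi=\Phi_{-t_0}$, so $\xi$ is an isomorphism. \qed

\section{Examples and open questions}\label{ScEx}
\subsection{Proof of Theorem \ref{ThRoots}}
Let $H$ be the Heisenberg group, that is, $\R^3$ with the product
$$(a,b,c)(a',b',c')=(a+a',\,b+b',\,c+c'+ab').$$
Let $V=(H/\Z^3)\times\T$. It is a nilmanifold of the group $H\times\R$. We write $\pi:V\to\T^3$ for the projection to the coordinates $(a,b,\theta)$. For $s\in\T$, let $z_s$ be the central translation by $(0,0,s)$, and let $\sigma_s(p,\theta)=(p,\theta+s)$. Define
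$$\Phi_t(p,\theta)=(\gamma_tp,\ \theta+t),\qquad R(p,\theta)=(z_\theta\,\gamma p,\ \theta),$$
where
$$\gamma_t=\big(\sqrt2\,t,\ \sqrt3\,t,\ \sqrt6\,t^2/2\big),\qquad \gamma=(-1/\sqrt3,\ 0,\ 0).$$
Since $(0,0,t)\,\gamma\gamma_t=\gamma_t\gamma$, the maps $R$ and $\Phi_t$ commute. Both commute with $z_s$ and induce translations on $\T^3$. So $V$ is a tower.

Recall that a nilflow is ergodic if its maximal torus factor is, and that in this case its eigenfunctions are the multiples of characters of that torus \cite{AGH}. As $\sqrt2,\sqrt3,1$ are rationally independent, $V$ is ergodic. Thus $F=F_{Y\times V}$ is a real analytic volume preserving K-diffeomorphism in dimension $2+3+4=9$.

Let $\xi$ be an automorphism of $V$ commuting with $\Phi_t$. The function $\pi\circ\xi-\pi$ is invariant, and hence constant. Therefore $\xi(v)=z_{\varphi(v)}\,nv$ for some $n\in H\times\R$ and some measurable $\varphi:V\to\T$. We have $n\Phi_t=z_{\lambda t}\Phi_tn$ for some $\lambda\in\R$, so $\varphi\circ\Phi_t=\varphi-\lambda t$. Hence $e^{2\pi i\varphi}$ is an eigenfunction, and $\varphi=\langle j,\pi\rangle+\mathrm{const}$ with $j=(j_1,j_2,j_3)\in\Z^3$. It follows that for all $s$
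$$\xi z_s=z_s\xi,\qquad \xi\sigma_s=z_{j_3s}\,\sigma_s\xi .$$
These relations determine the integer $\deg\xi=j_3$, and they show that it is additive under composition. Moreover $\deg\Phi_t=0$ and $\deg R=1$.

For $S\in C(F)$ take $u$ and $\xi$ from Theorem \ref{ThRig}, and put $\deg S=\deg\xi$. By ergodicity, $u$ is unique up to a constant. So $\xi$ is unique up to composition with some $\Phi_t$, and $\deg S$ is well defined. If $(u,\xi)$ and $(u',\xi')$ correspond to $S$ and $S'$, then $(u\circ S'+u',\ \xi\xi')$ corresponds to $SS'$. Thus $\deg$ is a homomorphism. The pair $(\tau,R)$ corresponds to $F$, so $\deg F=1$. If $S^k=F$, then $S\in C(F)$ and $k\deg S=1$, which is impossible for $k\geq2$. \qed

\subsection{Proof of Theorem \ref{ThPairs}}
(a) Consider the circle with $\Phi_t\theta=\theta+t$. Let $V$ and $V'$ be the towers with $R\theta=\theta$ and $R\theta=\theta+1/2$, respectively. Then $F_{Y\times V}$ and $F_{Y\times V'}$ have the same square. They are not isomorphic by Theorem \ref{ThRig}.

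(b) Let $\cO\subset\mathrm{Mat}_2(\R)$ be an order in an indefinite quaternion division algebra over $\mathbb Q$. The group $\Gamma=G\cap(1+3\cO)$ is a cocompact lattice in $G$. Let $k\geq1$ be the largest integer with $\Gamma\subset1+3^k\cO$. The lattices
$$L_1=\cO,\qquad L_2=\Z+3^k\cO$$
are invariant under left multiplication by $\Gamma$. Set
$$\hat G=G\ltimes\mathrm{Mat}_2(\R),\qquad Z_i=\hat G/(\Gamma\ltimes L_i),\qquad F_i=F_{Z_i}.$$
The inclusions $3^kL_1\subset L_2\subset L_1$ give $G$-equivariant finite coverings between $Z_1$ and $Z_2$ in both directions. These induce the required factor maps.

Each $Z_i$ is a bundle of $4$-tori over $Y=G/\Gamma$. Since we work in a division algebra, $\Gamma$ acts freely on the nontrivial characters of the torus. So $L^2(Z_i)\ominus L^2(Y)$ is a multiple of the regular representation, and $Z_i$ has a spectral gap. By Lemma \ref{LmK}, $F_i$ has the K property.

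Suppose that $S$ is an isomorphism from $F_1$ to $F_2$. Apply Proposition \ref{PrCocycle}, with $V$ a point, to the composition of $S$ with the projection to $Y$. We find that $\tau\circ S_X$ is cohomologous to $\tau$. Cohomologous roofs give isomorphic special flows, so $W\times Z_1$ and $W\times Z_2$ are isomorphic. Now $W$ is Bernoulli, and the unipotent flow $h_t$ on $Z_i$ has zero entropy. Hence the Pinsker factor of $W\times Z_i$ is $Z_i$, and the flows on $Z_1$ and $Z_2$ are isomorphic.

An isomorphism between ergodic unipotent flows on quotients of connected Lie groups by lattices is affine, provided that the lattices contain no nontrivial normal subgroup of the ambient group \cite{Wit85, Rat90}. This applies because $\hat G$ has trivial center. So an automorphism of $\hat G$ maps $\Gamma\ltimes L_1$ onto $\Gamma\ltimes L_2$. It preserves the radical, and hence maps $L_1$ onto $L_2$. As $\Gamma$ acts trivially on $L_1/3L_1$, it must act trivially on $L_2/3L_2$.

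Take $g=1+3^kw\in\Gamma$ with $w\in\cO\setminus3\cO$. Since $1\in L_2$, we have $3^kw=g-1\in3L_2$. As $\mathbb Q\cap\cO=\Z$, this gives $w\in j+3\cO$ for some integer $j$. The equation $\det g=1$ reads $\mathrm{tr}\,w=-3^k\det w$. So $3$ divides $2j$, and $w\in3\cO$. This is a contradiction. \qed

\subsection{Open questions}
On surfaces, smooth area preserving K-diffeomorphisms are Bernoulli by Pesin theory, so they have roots of all orders. Our construction suggests two problems.

(a) Find the smallest dimension in which there is a real analytic volume preserving K-diffeomorphism without roots.

(b) Decide whether Theorem \ref{ThRig}(b) holds for all zero entropy fibers $V$ and $V'$ with ergodic flow.

\appendix
\section{The Pinsker algebra of $F_Z$}
We prove Lemma \ref{LmK}. For $x,x'$ on the same stable line of $f$, respectively on the same unstable line, put
$$H^s(x,x')=\sum_{n\geq0}\big(\tau(f^nx)-\tau(f^nx')\big),\qquad
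H^u(x,x')=-\sum_{n<0}\big(\tau(f^nx)-\tau(f^nx')\big).$$
Fix a generating Markov partition for $f$. Let $\eta(x)$ be the stable segment of points with the same forward itinerary as $x$. The sets
$$\tilde\eta(x,z)=\{(x',\Phi_{H^s(x,x')}z):\ x'\in\eta(x)\}$$
form a measurable partition. Its conditional measures are given by length in $x'$, because $\Phi_t$ preserves measure. Since $R$ commutes with $\Phi_t$, the partitions $F_Z^n\tilde\eta$ increase with $n$, and they converge to the partition into points. By the Rokhlin--Sinai theorem \cite{RS61}, these two properties imply that the Pinsker algebra is measurable with respect to $F_Z^{-n}\tilde\eta$ for every $n$.

Let $\varphi$ be bounded and Pinsker measurable, and write $\varphi_x=\varphi(x,\cdot)\in L^2(Z)$. For almost every $x$, the segments $f^{-n}\eta(f^nx)$ exhaust the stable line of $x$. Hence
\begin{equation}\label{EqHolon}
\varphi_x=\varphi_{x+a}\circ\Phi_{H^s(x,x+a)},\qquad \varphi_x=\varphi_{x+b}\circ\Phi_{H^u(x,x+b)}
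\end{equation}
for almost every $x$, almost every stable vector $a$ and almost every unstable vector $b$. The second identity comes from the same argument for $F_Z^{-1}$. Going around the parallelogram spanned by $a$ and $b$, we get $\varphi_x\circ\Phi_{\Theta(x,a,b)}=\varphi_x$ for almost all $(x,a,b)$, where
$$\Theta(x,a,b)=\sum_{n\in\Z}\Big[\tau(f^nx)-\tau(f^n(x+a))-\tau(f^n(x+b))+\tau(f^n(x+a+b))\Big].$$
The function $\Theta$ is continuous and vanishes at $a=b=0$. Its Fourier coefficient in $x$ at the frequency $(1,0)$ equals
$$\tfrac14\,(1-e^{2\pi ia_1})(1-e^{2\pi ib_1}),$$
so $\Theta$ is not identically zero. The set of $x$ with $\Theta(x,\cdot,\cdot)\not\equiv0$ is therefore nonempty, open and $f$-invariant, and so it has full measure.

The times $t$ with $\varphi_x\circ\Phi_t=\varphi_x$ form a closed subgroup of $\R$. For almost every $x$, this subgroup contains the range of $\Theta(x,\cdot,\cdot)$, which is a nondegenerate interval. Thus $\varphi_x$ is invariant under the flow. Now \eqref{EqHolon} becomes $\varphi_x=\varphi_{x+a}=\varphi_{x+b}$, so $\varphi_x$ does not depend on $x$. \qed

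\end{document}
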